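# Computing the geometry of pushdown and branching vector addition systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guttenberg, Raskin and Esparza proved a partition theorem for Petri sets and showed that the partition is computable for vector addition systems. We prove that the partition exists and is computable for every set defined by stratified monotone Horn clauses over Presburger arithmetic. This class covers pushdown, branching and extended branching vector addition systems, so semilinearity is decidable for all three. We also prove that these clauses admit semilinear inductive invariants. In particular, reachability is decidable for extended branching vector addition systems, and satisfiability is decidable for FO²(<,+1,∼) on data trees.

## 1. Introduction

Let X be a Petri set. Guttenberg, Raskin and Esparza [GRE, Theorem 1.1] proved that every semilinear set has a finite partition into full linear cells such that each cell is disjoint from X, is contained in X, or meets X in an irreducible set whose hybridization is the cell. (Definitions are in Section 2.) They proved the partition computable when X is the reachability set of a vector addition system, with or without states (VASS). This yields Hauschildt's theorem [H] that semilinearity of such sets is decidable.

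### Best previous results

- **Nested zero tests.** Guttenberg, Czerwiński and Lasota [GCL] extended the effective theory to VASS with nested zero tests. They decide semilinearity in Ackermannian time.
- **Pushdown VASS (PVASS).** Leroux, Praveen, Schnoebelen and Sutre [LPSS] showed that the sets they define are finite unions of shifted periodic sets. Guttenberg, Keskin and Meyer [GKM] proved reachability decidable by a KLM-style decomposition.
- **Branching VASS (BVASS).** Bizière, Leroux and Sutre [BLS1] showed, non-effectively, that their reachability sets are VASS sections, hence Petri sets. They also showed that the reachability set can be computed if it is semilinear. They later proved reachability decidable using semilinear invariants [BLS2].
- **Extended BVASS (EBVASS).** Jacquemard, Segoufin and Dimino [JSD] proved that reachability is equivalent to satisfiability of FO²(<,+1,∼) on finite data trees, and left decidability open.

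### Results

A **monotone program** has finitely many predicates q, each with an arity k_q and a level in ℕ. A *fact* is q(α) with α ∈ ℕ^{k_q}. The program has finitely many rules

  q(α₀) ← q₁(α₁), …, q_m(α_m), (α₀,…,α_m) ∈ φ,

where m ≥ 0, φ is semilinear, and no q_i has a higher level than q. If q_i has the same level as q, premise i is *recursive*. In that case we require that the two arities agree and that φ is closed under adding any one vector of ℕ^{k_q} to both α₀ and α_i.

A set is **definable** if it is the set of derivable values of a predicate of a monotone program. Section 2 shows that this covers all the models above.

**Theorem A.** Every definable set X is a Petri set. Given a program for X and a semilinear set S, one can compute a partition S = S₁ ∪ … ∪ S_n into full linear sets such that for each i one of the following holds, and one can compute which:

1. X ∩ S_i = ∅;
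2. S_i ⊆ X;
3. X ∩ S_i is irreducible with hybridization S_i.

**Theorem B.** If a semilinear set of facts contains all derivable facts of a monotone program, then it contains a semilinear set closed under the rules. Hence emptiness of definable sets is decidable.

**Corollary C.**

1. For definable X, in particular for PVASS, BVASS and EBVASS, it is decidable whether X is semilinear and whether X contains a given semilinear set S. If S∖X is infinite, it contains an infinite linear set.
2. EBVASS reachability and satisfiability of FO²(<,+1,∼) on finite data trees are decidable.

To my knowledge, the following are new:

- computability of the partition, and decidability of semilinearity, for each of PVASS, BVASS and EBVASS;
- the Petri property and semilinear invariants for PVASS and EBVASS;
- Corollary C(2).

The proofs use no earlier reachability algorithm. They give no complexity bound.

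## 2. Preliminaries

### Geometry

A *monoid* (periodic set) is a set P ⊆ ℕ^k that contains 0 and is closed under addition. We write cone(E) for the **closed** real convex cone generated by E. A cone is *polyhedral* if it is generated by finitely many **rational** vectors. Interiors are relative to the linear span. We use two standard facts throughout:

- the sum of a spanning family of elements of a cone is an interior point;
- every rational interior point of cone(P) has a positive integer multiple in P.

Put Fill(P) = (P−P) ∩ cone(P). It is finitely generated when cone(P) is polyhedral.

A *simple* set is L = b + ℕq₁ + … + ℕq_r with linearly independent periods q_i. The coefficients of the q_i are the *L-coordinates*. Simple sets are full linear in the sense of [GRE]. Every semilinear set is effectively a finite disjoint union of simple sets [ES, I]. Its dimension is the largest r that occurs, with dim ∅ = −1. Put L(n) = L + n(q₁+…+q_r). Then dim(L∖L(n)) < dim L.

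The following definitions come from [L2, GRE].

- dir(P) is the convex cone of rational d such that x + ℕnd ⊆ P for some x and some integer n ≥ 1.
- P is *smooth* if dir(P) is first-order definable in (ℚ,+,≤) and every sequence in P has an infinite subsequence whose forward differences lie in dir(P).
- X is a *Petri set* if its intersection with every semilinear set is a finite union of translates of smooth monoids.
- A nonempty Y has *hybridization* c + Fill(P) if P is smooth and Y + P ⊆ Y ⊆ c + Fill(P). It is then *reducible* if it contains a translate of Fill(P), and *irreducible* otherwise.

We quote three results.

- **(G1)** [GRE, Proposition 3.9] If P and P′ are smooth, and Fill(P), Fill(P′) and their intersection have the same dimension, then P∩P′ is smooth and Fill(P∩P′) = Fill(P) ∩ Fill(P′).
- **(G2)** [GRE, Lemma 6.1] A semilinear set with a hybridization is reducible.
- **(G3)** [GRE, Corollary 6.4] If X is a Petri set, S is semilinear and S∖X is infinite, then S∖X contains an infinite linear set.

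### Programs

Semilinear sets are definable. Adding a level shows that definable sets are effectively closed under union, intersection, product and projection. For sets of facts, all notions are understood predicate by predicate.

The models of Section 1 are encoded as follows.

*VASS and BVASS.* The constraints are α₀ = a + α₁ + … + α_m with a ∈ ℤ^k.

*EBVASS.* A binary rule may in addition choose numbers n_j, subtract n_j from a specified counter of each premise, and add n_j to a specified counter of the sum. The only guards are nonnegativity conditions, so the rule is monotone.

*PVASS.* We use the equivalent grammar presentation [LPSS], in which T(x,y) means that a word derived from T leads from x to y. A production T → a gives the constraint y = x+a. A production T → T₁T₂ gives T(x,y) ← T₁(x₁,y₁), T₂(x₂,y₂) with constraint

  ∃ d₁,d₂ ≥ 0: x = x₁+d₁, y₁+d₁ = x₂+d₂, y = y₂+d₂.

This is correct because runs can be shifted upwards. Adding (a,b) to the conclusion and the first premise is absorbed by adding b to d₂. For the second premise, add a to d₁.

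*Nested zero tests.* Use induction on the longest tested prefix of counters, say of length i. The run segments between consecutive such tests form a definable relation E on the remaining counters, and E is closed under upward shifts. It is iterated by the monotone rule q(α′) ← p(α), E(u,u′), with constraint ∃w ≥ 0: α = u+w, α′ = u′+w.

Fix a program and let R be its set of derivable facts. By splitting constraints, we assume that each φ is b+M with M a finitely generated monoid. We may also assume that, for each recursive premise i, M contains all vectors that have the same Δ ≥ 0 in positions 0 and i and zero elsewhere.

For a set J of facts, let ⇝_J be the reflexive transitive closure of this relation: α is one premise of a rule instance with conclusion β, and all other premises lie in J. Write ⇝ for ⇝_R.

The relation ⇝ is effectively definable. Copy the rules on higher levels, carry the starting fact along in extra coordinates, and take the other premises from the original program.

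When two facts have the same predicate we write only their values. A chain between them uses only recursive premises, so

  α ⇝ β and Δ ∈ ℕ^k imply α+Δ ⇝ β+Δ.  (1)

## 3. Embeddings

This section adapts the order of Jančar [J] and Leroux [L1], and its tree versions [LPSS, BLS1].

A *derivation* is a finite ordered tree of rule instances in which the children's conclusions match the parent's premises. Write ι(n) ∈ b+M for the instance at node n, v(n) for the value of its conclusion, and v(t) for the value at the root of t. A *context* is such a tree with exactly one *hole*, a leaf carrying an arbitrary fact. We treat holes as instances of extra premise-free rules with M = ℕ^k.

Let s and t be two derivations or two contexts. An *embedding* f of s in t maps nodes to nodes so that:

- n and f(n) use the same rule, and the *increment* ι(f(n)) − ι(n) lies in its monoid M;
- the i-th child of n is mapped into the i-th subtree of f(n).

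Write s ⊴ t if there is an embedding, the roots have the same predicate, and v(s) ≤ v(t). By Dickson's lemma and Kruskal's theorem, ⊴ is a well-quasi-order (wqo).

Let f witness s ⊴ t. The *gap* of n is the path from f(n) up to the corresponding child of f(parent of n), or up to the root of t if n is the root. Together with the subtrees hanging off it, the gap is a possibly trivial context. Its two ends have the predicate of n. Their values are v(n)+δ_n at the bottom and v(n)+ε_n at the top, with δ_n, ε_n ≥ 0. If n has children n₁,…,n_m, its increment is (δ_n, ε_{n₁},…,ε_{n_m}).

**Lemma 1 (amalgamation).** Let f: s ⊴ t and f′: s ⊴ t′. There are g: t ⊴ t″ and g′: t′ ⊴ t″ with gf = g′f′. The increments of gf, and its change of root value, are the sums of those of f and f′.

*Proof.* Give each node n of s the sum of its two increments. Above it, place its gap in t shifted by δ′_n, and then its gap in t′ shifted by ε_n. The value passes from v(n)+δ_n+δ′_n through v(n)+ε_n+δ′_n to v(n)+ε_n+ε′_n, which is what the parent requires. Shifting changes instances by elements of their monoids, so t and t′ both embed in the result. ∎

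The *pumps* of a derivation s are P(s) = {v(t)−v(s) : s ⊴ t}. By Lemma 1 and transitivity,

  s ⊴ t implies P(s) ⊆ P(t) and v(t)−v(s)+P(t) ⊆ P(s).  (2)

Hence P(s) is a monoid, and comparable derivations have the same Fill(P(·)). By the wqo property, every definable set is a finite union of sets v(σ)+P(σ).

For a context A, define P°(A) in the same way using hole values. It satisfies the analogue of (2).

Let t have root monoid M and immediate subtrees t₁,…,t_m. Then:

- **(P1)** If (p₀,…,p_m) ∈ M and p_i ∈ P(t_i) for all i ≥ 1, then p₀ ∈ P(t).
- **(P2)** If p ∈ P(t), p′ ≥ 0 and v(t)+p ⇝ v(t)+p′, then p′ ∈ P(t).

Conversely, every pump of t arises from (P1) followed by (P2).

A *site* x is a derivation with a distinguished node. It splits into the subtree t_x at that node and the context A_x above it. Put x ⊴ x′ if t_x ⊴ t_{x′} and A_x ⊴ A_{x′}. This is a wqo.

Equivalently, x ⊴ x′ if some ⊴-embedding of the ambient derivations has x′ on the gap of x, with the same predicate and with v(x′) ≥ v(x). In particular, both ends of the gap of x are ⊵ x. Applying Lemma 1 to both halves shows that any two sites ⊵ x have a common upper bound. Put

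  D(x) = {v(x′)−v(x) : x ⊴ x′} = P(t_x) ∩ P°(A_x).

## 4. Pump cones are polyhedral

We first give finite certificates for membership in cone(P(σ)). We then show that finitely many certified vectors generate this cone.

### Certified moves

A *frame* is a pair F = (t,U), where t is a derivation and U is a real subspace spanned by P(t)∩U. Put B(F) = cone(P(t)∩U).

Two frames (t,U) and (t′,U) are *equivalent* if each of t, t′ can be reached from the other by steps of two kinds:

- pass to a ⊴-comparable derivation whose value differs by a vector of U;
- pass to a derivation that has the current one as its immediate subtree at a recursive premise.

By (2), the first step preserves cone(P(·)∩U). By (P1), the second can only enlarge it. So equivalent frames have the same cone.

Let B = B(F). An interior point of B is positive in every coordinate that does not vanish on U. Hence every finite subset of U has a coordinatewise upper bound in B.

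Call g ∈ U a *move* of F if there is a threshold w ∈ U such that

  z ∈ B and z ≥ w imply z+g ∈ B.

Moves are closed under nonnegative scaling. They are also closed under sums: for g+g′, take a threshold above w and w′−g. Elements of B are moves. Conversely, **a nonnegative move lies in B**, because z+ng ∈ B for some z and all n.

**Lemma 2.** If (t,U) is a frame, e ∈ U and v(t) ⇝ v(t)+e, then e is a move.

*Proof.* Let z be a rational interior point of B with z+e ≥ 0. Choose N ≥ 1 with Nz ∈ P(t). Then Nz+je ≥ 0 for 0 ≤ j ≤ N, so (1) and (P2) give N(z+e) ∈ P(t). Thus z+e ∈ B.

Fix an interior point γ. Every z ∈ B with z ≥ γ−e is a limit of points of the kind just treated, so z+e ∈ B. ∎

Let t have root monoid M and immediate subtrees t₁,…,t_m. Frames F = (t,U) and F_i = (t_i,U_i) are *compatible* if for every i there are

- a sum γ_i of a spanning family in P(t_i)∩U_i, and
- a vector μ^i ∈ M ∩ (U × P(t₁) × … × P(t_m)),

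such that v(t_i)+γ_i ⇝ v(t_i)+μ^i_i.

**Lemma 3.** Let these frames be compatible, and let I be a set of recursive premises whose frames are equivalent to F. Let (Δ₀,…,Δ_m) ∈ cone(M), with Δ_i ∈ U for i ∈ I∪{0} and Δ_i ∈ B(F_i) for all other i. Then g = Δ₀ − Σ_{i∈I} Δ_i is a move of F.

*Proof.* First let I = ∅. We show that Δ₀ ∈ B(F).

Put μ = Σ_i μ^i and fix a rational η > 0. Each Δ_i+ηγ_i is interior to B(F_i). Choose a rational point Δ′ of the polyhedral cone cone(M) ∩ (U×U₁×…×U_m), close enough to Δ that each Δ′_i+ηγ_i is still interior. For a suitable N ≥ 1 we have Nη ∈ ℕ, NΔ′ ∈ M and N(Δ′_i+ηγ_i) ∈ P(t_i).

Apply v(t_i)+γ_i ⇝ v(t_i)+μ^i_i a total of Nη times, using (1) and (P2). This gives N(Δ′_i+ημ^i_i) ∈ P(t_i). Adding Nημ^j_i for all j ≠ i gives N(Δ′_i+ημ_i) ∈ P(t_i). By (P1), N(Δ′₀+ημ₀) ∈ P(t)∩U. Let Δ′ → Δ and then η → 0.

Now let I ≠ ∅, and let z ∈ B(F) satisfy z/|I| ≥ Δ_i for all i ∈ I. For each i ∈ I, add z/|I| − Δ_i to positions 0 and i. The tuple stays in cone(M). Position 0 becomes z+g, and each position i ∈ I becomes z/|I| ∈ B(F_i). The first case gives z+g ∈ B(F). ∎

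The *certified moves* of frames are generated by these rules:

- Lemma 2;
- Lemma 3 for rational Δ, where each Δ_i with i ∉ I∪{0} is a certified move of F_i (being nonnegative, it then lies in B(F_i));
- nonnegative rational combinations;
- transfer between equivalent frames.

Certified moves are moves. Every hypothesis in these rules has a finite checkable witness, so certified moves are recursively enumerable.

### Finite generation

**Proposition 4.** For every derivation σ, cone(P(σ)) is polyhedral, and its rational points are certified moves of (σ, span P(σ)).

*Proof.* Form a directed graph on all sites, with arcs in both directions between comparable sites and an arc from each site to its parent. By the wqo property, it has finitely many strongly connected components.

Levels never decrease along arcs, so parent arcs within a component use recursive premises. For a component Γ, let U_Γ be the span of all D(x) with x ∈ Γ.

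*Step 1: each D(x), x ∈ Γ, spans U = U_Γ.*

Consider cone(P(t_x)∩U) and cone(P°(A_x)∩U). By (2), neither changes between comparable sites. If x is a child of y and both lie in Γ, then shifting the instance at y gives P(t_x) ⊆ P(t_y) and P°(A_y) ⊆ P°(A_x). By strong connectivity, both cones are constant on Γ.

Both cones therefore contain all D(x), x ∈ Γ, so their intersection has nonempty interior in U. For every x ∈ Γ, each rational point of this interior has a multiple in P(t_x) ∩ P°(A_x) = D(x). This proves Step 1.

Thus the pairs F_x = (t_x,U_Γ), x ∈ Γ, are equivalent frames.

*Step 2: the frames of a site y and its children x_i are compatible.*

Let γ_i ∈ D(x_i) be the sum of a spanning family in D(x_i). It is realized by some x_i ⊴ x′_i. Let μ^i be the increment at y of the corresponding embedding. Its entries lie in D(y), D(x₁),…,D(x_m). The part of the gap above x′_i gives the required relation ⇝.

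*Step 3: the generators.*

We construct, for each component Γ, a polyhedral cone K_Γ of nonnegative vectors that contains every D(x), x ∈ Γ, and whose rational points are certified moves of the F_x. We use induction on the acyclic graph of components. So assume this is done for every other component that has an arc into Γ.

Let y ∈ Γ have rule monoid M and children in components Γ_i. Put I = {i : Γ_i = Γ} and

  G_y = {Δ₀ − Σ_{i∈I} Δ_i : Δ ∈ cone(M), Δ_i ∈ U for i ∈ I∪{0}, Δ_i ∈ K_{Γ_i} for the other i}.

This cone is polyhedral, and its rational points are certified by Lemma 3. It depends only on the rule and the components involved, so only finitely many cones G_y occur.

A *loop* is a pair (x,y) of sites of Γ in one derivation, with x strictly below y, the same predicate, and *effect* v(y)−v(x) ∈ U. Its effect is certified by Lemma 2. Order loops by comparing t_x, the context between x and y, and A_y, each under ⊴. This is a wqo, so the loops have a finite basis.

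Let G be generated by the cones G_y and the effects of the basis loops. It is polyhedral, and its rational points are certified.

*Step 4: G contains every loop effect and every D(y), y ∈ Γ.*

Consider an embedding s ⊴ s′ of one of two kinds:

- (a) between the middle contexts of loops (x,y) ⊴ (x′,y′);
- (b) between t_y and t_{y′}, for sites y ⊴ y′ of Γ.

In both cases it extends to the ambient derivations. So both ends of the gap of a node n are sites ⊵ n, and δ_n, ε_n ∈ D(n).

Let V be the set of nodes of s that lie in Γ, counting the hole as x in case (a). It is closed under ancestors in s. Telescoping gives

  v(y′) − v(y) = Σ_{n∈V} (ε_n − δ_n) + Σ_{n∈V} (δ_n − Σ_{children n′ of n in V} ε_{n′}).  (3)

Each term of the first sum is zero or is the effect of the loop formed by a gap. Each term of the second sum lies in G_n, except that the hole in case (a) contributes v(x′)−v(x).

Now let (x′,y′) be any loop, and take a basis loop (x,y) ⊴ (x′,y′). By (3), the effect of (x′,y′) is the sum of the effect of (x,y), elements of cones G_n, and effects of gap loops. The gap loops have strictly smaller middle contexts, because s has a node other than its hole. By induction on the size of the middle context, all loop effects lie in G.

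Case (b) of (3) now gives D(y) ⊆ G. So we can take K_Γ = G ∩ ℝ^k_{≥0}.

Finally, let x be the root site of σ, lying in Γ. Then D(x) = P(σ), and U_Γ = span P(σ) by Step 1. Hence P(σ) ⊆ K_Γ ⊆ B(F_x) = cone(P(σ)). ∎

## 5. Semilinear invariants

### Approximation

Lemmas 5 and 6 follow Leroux's method of linearization and induction on dimension [L1]. See also [GRE, Corollary 6.5] and the forward construction of invariants in [BLS3].

Say that Y *fills* a simple set L if Y meets every ray x+ℕw, where x ∈ L and w is a combination of the periods of L with positive integer coefficients.

**Lemma 5.** Let Y and Z be disjoint definable sets.

- (a) For semilinear S, the set Y∩S is covered by finitely many simple subsets of S that Y fills.
- (b) If Y fills L, then Z ∩ L(n) = ∅ for some n.
- (c) Some semilinear set contains Y and is disjoint from Z.

*Proof.* (a) Use induction on dim S. We may assume S is simple. Write Y∩S as a finite union of sets a+P with P = P(σ). Reading these in S-coordinates shows a+Fill(P) ⊆ S. By Proposition 4, a+Fill(P) is semilinear. Split it into simple sets, and handle those of dimension below dim span P by induction.

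For a ray x+ℕw of a remaining piece, w is interior to cone(P), and x−a = p−p′ with p,p′ ∈ P. For small rational η > 0, the vector w−ηp′ is interior. So N(w−ηp′) ∈ P for some N such that Nη is a positive integer. Then Nw−p′ ∈ P, and x+Nw ∈ a+P ⊆ Y.

(b) Otherwise Z∩L contains a sequence that is strictly increasing in every L-coordinate. Two of its points have comparable derivations. Their difference is a pump, so Z contains a ray that Y meets, a contradiction.

(c) We separate Y∩S from Z by induction on dim S. For each L in the cover from (a), take the set L(n) from (b) and apply induction to L∖L(n). ∎

**Lemma 6.** Let c be a closure operator that maps semilinear sets to definable sets. Suppose that for all semilinear A, S with c(A) ⊆ S there is a semilinear A′ ⊇ c(A) with c(A′) ⊆ S. Then A′ can be chosen with c(A′) = A′.

*Proof.* Use induction on dim(S∖A). If S = A, take A′ = A.

Otherwise cover c(A)∖A by simple sets L_j ⊆ S∖A filled by c(A), and put S′ = A ∪ ⋃L_j. Apply the hypothesis to A and S′ to obtain A′. By Lemma 5(b), applied to the complement of A′, the set A′ contains all L_j(n) for some n. So dim(S′∖A′) < dim(S∖A), and induction applies to A′ and S′. ∎

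Call a semilinear superset of R a *neighbourhood*.

**Lemma 7.**

- (a) For every neighbourhood S there is a neighbourhood J such that every rule instance with all premises in J has its conclusion in S.
- (b) For every semilinear relation T containing ⇝ there is a neighbourhood J such that T contains ⇝_J.

*Proof.* We first claim that every semilinear E ⊇ R^m contains J^m for some neighbourhood J. By Lemma 5(c), choose a neighbourhood J₁ disjoint from the definable set

  {α : (α,ξ) ∉ E for some ξ ∈ R^{m−1}}.

Then apply induction on m to {ξ : J₁×{ξ} ⊆ E}, and intersect the two neighbourhoods. This proves the claim, and (a) follows.

For (b), consider the closure operator on sets of pairs

  c(A) = {(ξ,β) : (ξ,α) ∈ A and α ⇝ β for some α}.

It satisfies the hypothesis of Lemma 6: use Lemma 5(c) to separate c(A) from the pairs whose closure is not contained in S. So there is a semilinear T′ = c(T′) between the identity relation and T.

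Fix a rule and one of its premises. Consider the tuples of other premises for which the resulting steps α to β preserve T′ in its second component. They form a semilinear set containing R^{m−1}. Apply the claim, and intersect over all rules and premises. Then ⇝_J preserves T′, so it is contained in T′. ∎

### The key lemma

The next lemma controls chains that use arbitrarily many side premises from an overapproximation of R.

**Lemma 8.** Let R fill the simple set L. There is a neighbourhood J with the following property. For every neighbourhood S there is an n such that

  α ∈ L(n), β ∈ L and α ⇝_J β imply β ∈ S.

*Proof.* Let q₁,…,q_r be the periods of L. For H ⊆ {1,…,r}, put

  Λ_H = {Σ u_i q_i : u ∈ ℤ^r, u_i ≥ 1 for i ∈ H},

  W_H = {β : β+u ⇝ β for some u ∈ Λ_H},

where all facts have the predicate of L. By (1), W_H is upward closed, and hence semilinear.

The condition "for every H, if α−β ∈ Λ_H then β ∈ W_H" is therefore semilinear. It holds whenever α ⇝ β. By Lemma 7(b), there is a neighbourhood J such that it holds whenever α ⇝_J β.

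Suppose this J fails for some S. Choose α_n ∈ L(n) and β_n ∈ L∖S with α_n ⇝_J β_n. Pass to a subsequence on which each L-coordinate of β_n is constant or strictly increasing, and let H index the constant ones. After discarding finitely many terms, α_n−β_n ∈ Λ_H, so β_n ∈ W_H. Let β be the first remaining term, and fix u ∈ Λ_H with β+u ⇝ β.

The set Z = {α : α ⇝ β′ for some β′ ∉ S} is definable and disjoint from R. By Lemma 5(b), it is disjoint from some L(N).

For large n we have β_n+Nu ∈ L(N), and β_n+ju ≥ β for all 0 ≤ j ≤ N. Indeed, each addition of u increases the L-coordinates in H, and the other L-coordinates of β_n tend to infinity. By (1),

  β_n+Nu ⇝ β_n+(N−1)u ⇝ … ⇝ β_n ∉ S.

So β_n+Nu ∈ Z∩L(N), a contradiction. ∎

### Proof of Theorem B

Let c(A) be the set of facts derivable when A is added as a set of axioms. For semilinear A, this is the set R of another monotone program. By Lemma 6, it suffices to prove the following for every program: each neighbourhood S contains c(J) for some neighbourhood J.

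There are countably many neighbourhoods. Using Lemma 7(a), choose neighbourhoods S = J₁ ⊇ J₂ ⊇ … such that:

- every neighbourhood contains some J_j;
- premises in J_{j+1} yield conclusions in J_j.

Suppose that for every N there is a proof tree with leaves in J_N and root outside J₁. We choose a descending sequence of its nodes β₁^N,…,β_N^N.

At stage j, start from a node outside J_j: the root if j = 1, and β_{j−1}^N otherwise. In its subtree take a lowest node outside J_j. This node is not a leaf, and it has a child outside J_{j+1}. Let β_j^N be that child. Its whole subtree lies in J_j. Hence

  β_j^N ∈ J_j∖J_{j+1}, and β_l^N ⇝_{J_j} β_j^N for j < l ≤ N.  (4)

Fix a nonprincipal ultrafilter on ℕ, and read "almost all" with respect to it. Call a set E of facts *large* if, for almost all j, we have β_j^N ∈ E for almost all N. The large sets form an ultrafilter that contains every neighbourhood.

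Choose a large simple set L₀ of least dimension. Cover R∩L₀ by simple subsets of L₀ filled by R. These sets and the complement of L₀ together form a neighbourhood, so one of the simple sets, L, is large. By minimality of the dimension, every L(n) is large.

Now make the following choices in order.

1. Take J from Lemma 8 for L.
2. Choose j such that J_j ⊆ J and β_j^N ∈ L for almost all N.
3. Take n from Lemma 8 for the neighbourhood J_{j+1}.
4. Choose l > j such that β_l^N ∈ L(n) for almost all N.

For some N ≥ l, both memberships hold. Lemma 8 and (4) give β_j^N ∈ J_{j+1}, which contradicts (4). This proves that invariants exist.

To decide emptiness of a predicate, enumerate derivations in parallel with semilinear sets that are closed under the rules and contain no fact of that predicate. Closure is decidable in Presburger arithmetic. ∎

In particular, inclusion of a definable set in a semilinear set is decidable.

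## 6. Definable sets are Petri sets

We assume from now on that the output predicate of a program occurs in no premise. This is arranged by adding a level. An *output derivation* has this predicate at its root.

**Lemma 9.** Each P(σ) is effectively definable. So is, for each r,

  Π_r = {(p₁,…,p_r) : p₁,…,p_r ∈ P(τ) for one output derivation τ}.

*Proof.* The first claim follows by induction on σ from (P1), (P2) and the definability of ⇝.

For the second, introduce predicates q*(α,p₁,…,p_r). They have the same relative levels as the predicates q and lie above the program for ⇝. The intended meaning is that some derivation of q(α) has all the p_j as pumps. There are two kinds of rules.

- For each original rule b+M, require the α-components to form a tuple in b+M and, for each j, the p_j-components to form a tuple in M.
- Derive q*(α,p′₁,…,p′_r) from q*(α,p₁,…,p_r) and lower-level premises q(u_j) ⇝ q(u′_j). The constraint is that, for each j, some w_j ≥ 0 satisfies α+p_j = u_j+w_j and α+p′_j = u′_j+w_j.

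Both kinds are monotone. By (1), they implement exactly (P1) and (P2). ∎

**Proposition 10.** Every P = P(σ) is smooth, and Fill(P) is computable. Hence definable sets are Petri sets.

*Proof.* Take a program defining P, and let Y be the set Π₁ of that program. Then Y ⊆ dir(P). By the wqo property, every sequence in P has a subsequence with forward differences in Y. This proves the sequence condition. Applied to rays, it also shows that dir(P) = ℚ_{≥0}Y. Since dir(P) is convex, it is the rational conic hull of Y.

We show that the rational conic hull of any definable Y is first-order definable in (ℚ,+,≤), by induction on dim span Y. Write Y = ⋃(v(τ_i)+P(τ_i)). Then cone(Y) is generated by the v(τ_i) and the cones cone(P(τ_i)), so it is polyhedral. The hull consists of the rational interior points of cone(Y) and the hulls of the intersections of Y with its finitely many proper faces. Induction applies to these intersections. So P is smooth.

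To compute Fill(P), search for a finite E ⊆ P and a finite set K of nonnegative certified moves of (σ, span E) such that

  P ⊆ ℤE ∩ cone(K),

where ℤE is the group generated by E. The inclusion is decidable, and the search succeeds by Proposition 4. On success, ℤE = P−P and cone(K) = cone(P).

The last claim follows because definable sets are closed under intersection with semilinear sets. ∎

## 7. Computing all the fills

The wqo property gives a finite basis of output derivations, but no way to recognize one. The next proposition supplies a computable substitute. It plays the role of the ideal decomposition of VASS runs in [LS].

**Proposition 11.** One can compute output derivations σ₁,…,σ_n with the following property. Put Q_i = Fill(P(σ_i)) and H_i = v(σ_i)+Q_i. For every output derivation τ there is an i with Fill(P(τ)) = Q_i and v(τ) ∈ H_i.

*Proof.* A *chart* consists of:

- finitely many derivations, with set of sites 𝒩;
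- a set of *links*, which are unordered pairs of sites in 𝒩 that have a common upper bound;
- for each y ∈ 𝒩, the increment μ_y at y of some ⊴-embedding of its derivation.

Charts are recursively enumerable. Given a chart, define θ(s) ⊆ 𝒩 by induction on the derivation s. Let s have root instance ι, root monoid M and immediate subtrees s_i. Start with all y ∈ 𝒩 such that:

- y uses the root rule of s;
- ι(y)+nμ_y−ι ∈ M for some n ∈ ℕ;
- for each i, the i-th child of y lies in θ(s_i).

Then close this set under parents and links to obtain θ(s).

*Claim 1. If y ∈ θ(s), then s embeds in t_{y′} for some y′ ⊵ y.*

Let y be a starting element. By induction, for each i there is a ⊴-embedding f_i of the derivation of y such that s_i embeds in the i-th subtree of f_i(y). Amalgamate all the f_i with n copies of the embedding that realizes μ_y. The image of y is the required y′.

The property passes to the parent of y by taking the image of that parent. It passes along a link because any two sites ⊵ y have a common upper bound. This proves Claim 1.

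*Claim 2. For Θ ⊆ 𝒩, the set X_Θ = {v(τ) : τ an output derivation, θ(τ) ⊆ Θ} is effectively definable.*

For each rule we have θ(s) = Φ(ι,θ(s₁),…,θ(s_m)), where Φ is Presburger definable. It is increasing in its set arguments, and it can only shrink when an element of M is added to ι.

Use predicates (q,Θ), at the level of q. Copy each rule for all choices of Θ,Θ₁,…,Θ_m, with the extra constraint Φ(ι,Θ₁,…,Θ_m) ⊆ Θ. This constraint is preserved by adding elements of M, so the program is monotone. It defines the sets X_Θ, which proves Claim 2.

Let σ_i be the output derivations of the chart, with root sites y_i. *Accept* the chart if

  X_Θ ⊆ ⋃{H_i : y_i ∈ Θ} for all Θ ⊆ 𝒩.

This is decidable by Claim 2, Proposition 10 and Theorem B.

*An accepted chart is correct.* Given τ, take Θ = θ(τ). Some i has v(τ) ∈ H_i and y_i ∈ θ(τ). By Claim 1, τ embeds in an output derivation t ⊵ σ_i. The output predicate occurs only at roots, so this embedding maps root to root, and τ ⊴ t. By (2), Fill(P(τ)) = Q_i.

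*Some chart is accepted.* For sites, write y ≼ z if a ⊴-embedding of the ambient derivations maps y to z. This is a wqo, by Kruskal's theorem with a marked node. Take the derivations of a finite basis, and include all possible links.

Choose μ_y so that every increment μ at y satisfies nμ_y−μ ∈ M for some n. To do so, consider each generator g of M such that some increment at y lies in g+M. Pick one such increment for each g, and add them using Lemma 1.

We show by induction on t_z that y ∈ 𝒩 and y ⊴ z imply y ∈ θ(t_z). Take a basis site y₀ ≼ z. Its children are ⊴ the corresponding children of z. By induction and the choice of μ_{y₀}, the site y₀ is a starting element of θ(t_z). Moreover, y is linked to y₀, since both are ⊴ z. So y ∈ θ(t_z).

The root of an output derivation τ is ≽ some y_i. Then σ_i ⊴ τ, so v(τ) ∈ H_i, and y_i ∈ θ(τ). Thus the chart is accepted, and enumeration finds an accepted chart. ∎

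## 8. The partition

Let C = c+Q be simple. Call a program *uniform on C* if its output set Y is a nonempty subset of C and Fill(P(τ)) = Q for every output derivation τ. The criterion in the next proof adapts Leroux's complete extractions [L2], also used in [GRE].

**Lemma 12.** For a program uniform on C, the set Y has hybridization C. One can decide whether Y is reducible and, if it is, compute x with x+Q ⊆ Y.

*Proof.* Let σ₁,…,σ_n be a basis of the output derivations. The algorithm will not need it. By (G1), P* = ⋂P(σ_i) is smooth with fill Q. By (2), P* ⊆ P(τ) for every output derivation τ. So Y+P* ⊆ Y, and C is a hybridization.

Let r = dim Q. We show that the following are equivalent.

- (i) x+Q ⊆ Y for some x.
- (ii) For all w₁,…,w_r ∈ Q there is (p₁,…,p_r) ∈ Π_r with p_j ∈ ℚ_{>0}w₁+…+ℚ_{>0}w_j for every j.
- (iii) There are finitely many output derivations τ_l and finite sets F_l ⊆ P(τ_l) with cone(Q) = ⋃cone(F_l).

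*(i) ⇒ (ii).* We show by induction on j that, for every x′ ∈ x+Q, some output derivation has its value in x′+ℕw₁+…+ℕw_j and has suitable pumps p₁,…,p_j. The case j = 0 is (i).

For the step, apply the hypothesis to x′ to get τ₁. Apply it to v(τ_l)+w₁+…+w_{j+1} to get τ_{l+1}. Some l < l′ satisfy τ_l ⊴ τ_{l′}. Then τ_l works, with p_{j+1} = v(τ_{l′})−v(τ_l).

*(ii) ⇒ (iii).* By Proposition 10 and quantifier elimination, cone(Q) has a rational simplicial subdivision such that each dir(P(σ_i)) is the set of rational points of a union of relatively open cells.

Take an r-dimensional cell, with generators w₁,…,w_r ∈ Q in any order. By (ii), suitable pumps p_j exist for some τ, and τ ⊵ σ_i for some i. By (2), they lie in dir(P(σ_i)). This cone therefore contains every partial sum w₁+…+w_j.

Every direction of P(σ_i) has a positive multiple that is a pump of some derivation ⊵ σ_i. This follows by applying the wqo property along a ray. By amalgamation, a single derivation has positive multiples of all r partial sums as pumps. As the cell and the order vary, the cones generated by these partial sums cover cone(Q).

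*(iii) ⇒ (i).* Compute finite sets E_l ⊆ Q with Q ∩ cone(F_l) = E_l+F_l*, where F_l* is the monoid generated by F_l. The finitely many vectors c+e−v(τ_l), for e ∈ E_l, lie in Q−Q = P*−P*. Adding a suitable p ∈ P* moves all of them into P*. So a search finds p with

  c+p+e−v(τ_l) ∈ P(τ_l) for all l and all e ∈ E_l.

Then c+p+Q ⊆ ⋃(v(τ_l)+P(τ_l)) ⊆ Y.

Condition (iii) is semidecidable. So is the failure of (ii): for fixed w₁,…,w_r, it says that the definable set Π_r is disjoint from a given semilinear set. Run the two searches in parallel. ∎

### Proof of Theorem A

The Petri property is Proposition 10. We compute the partition by recursion on dim S. After splitting S, we may assume that it is simple, of dimension r.

Apply Proposition 11 to a program for X∩S. As in Lemma 5(a), each H_i is contained in S. Partition S into simple cells, each contained in or disjoint from every H_i. Recurse on the cells of dimension below r. Output each remaining cell that is disjoint from X, which can be tested by Theorem B.

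Let C = c+Q be any other cell, and let τ be an output derivation with value in C. For some i we have v(τ) ∈ H_i and Fill(P(τ)) = Q_i. Then C ⊆ H_i. Hence Q lies in both the group and the closed cone generated by Q_i, so Q ⊆ Q_i. Both have dimension r, and (G1) gives Fill(P(τ)∩Q) = Q.

Add a new output rule that copies the value and requires it to lie in C, with rule monoid {(q,q) : q ∈ Q}. The pump monoids of the new output derivations are exactly the sets P(τ)∩Q. So the new program defines X∩C and is uniform on C.

Apply Lemma 12. If X∩C is irreducible, output C. Otherwise compute x with x+Q ⊆ X∩C, output x+Q, and recurse on C∖(x+Q), which has dimension below r. ∎

### Proof of Corollary C

Apply Theorem A with S = ℕ^k. If case 3 occurs, then X is not semilinear, by (G2). Otherwise X is the union of the cells of case 2.

For a general S, we have S ⊆ X exactly when every cell of its partition is of case 2. The statement about infinite linear sets follows from (G3) and the Petri property.

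Part 2 follows from Theorem B, the encoding of EBVASS in Section 2, and the equivalence proved in [JSD]. ∎
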